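# An asymptotic formula for the cubic moment of twisted automorphic $L$-functions to every squarefree modulus

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Reduction to a sum over matrices
3. Evaluation of the degenerate terms
4. Estimation of the dual sum
5. Evaluation of the cubic moment – Conclusion
6. Bilinear forms with $\kappa$
7. The weighted fourth moment
8. Averages over Hecke points
9. Estimation of the character sums

## 1. Introduction

A power moment of central values has two uses. An upper bound for it controls each member of the family, and an asymptotic formula tests the conjectures on how the values are distributed. For the moments which give the strongest individual bounds, the second use has lagged behind the first. In this paper we evaluate the cubic moment of Conrey and Iwaniec [CI], with no extra averaging and with no condition on the number of prime factors of the modulus.

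Let $q>1$ be odd and squarefree, let $\chi(n)=(\frac nq)$, and let $k\geqslant 12$ be even with $i^k=\chi(-1)$. Let $\mathcal F$ be an orthonormal Hecke basis of $S_k(\Gamma_0(q))$. For $f\in\mathcal F$ with first Fourier coefficient $a_f(1)$ put $\omega_f=(4\pi)^{1-k}\Gamma(k-1)|a_f(1)|^2$ and $L_f(s,\chi)=\sum\lambda_f(n)\chi(n)n^{-s}$. The moment in question is

$$\mathcal C_k(q)=\sum_{f\in\mathcal F}\omega_fL_f^3(\tfrac12,\chi).\tag{1.1}$$

The main theorem of [CI] is the estimate $\mathcal C_k(q)\ll q^\varepsilon$, which gives the Weyl bound $L_f(\frac12,\chi)\ll q^{1/3+\varepsilon}$. Conrey and Iwaniec predicted that $\mathcal C_k(q)\sim c_k(\log q)^3$ for primes $q$. For composite $q$ they pointed to a further obstruction, the loss of a constant at each prime factor.

Their upper bound has been extended to other aspects, characters, local types and number fields ([Yo], [PY1], [PY2], [HPY], [Ne]). The sharpest published result on (1.1) that we know is due to I. Petrow [Pe]. He wrote $\mathcal C_k(q)$ as the main term conjectured in [CFKRS] plus a dual fourth moment of Dirichlet $L$-functions, and deduced

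$$\mathcal C_k(q)\ll C^{\omega(q)}(\log q)^4,\qquad L_f(\tfrac12,\chi)\ll C^{\omega(q)}q^{\frac13}(\log q)^{\frac73}.\tag{1.2}$$

Here $\omega(q)$ is the number of prime factors and $C>1$. Thus the bound for the dual moment exceeds the main term both by a logarithm and by a power of the divisor function $\tau(q)$. C. Mujdei [Mu] recently obtained an asymptotic formula for prime power conductors after an additional average over characters. D. Frolenkov [Fr] has treated the weight aspect.

To state our result put

$$\gamma(s)=\Big(\frac q{2\pi}\Big)^s\frac{\Gamma(\frac k2+s)}{\Gamma(\frac k2)},\qquad Z(s)=\zeta(1+s)\prod_{p|q}(1-p^{-1-s}),$$

$$M_k(q)=8\operatorname*{Res}_{w=0}\operatorname*{Res}_{s=0}\frac{\gamma(s)^2\gamma(w)Z(2s)Z(s+w)^2}{sw}.\tag{1.3}$$

THEOREM 1.1. *There is an absolute constant $\delta>0$ such that, for every odd squarefree $q>1$ and every even $k\geqslant12$ with $i^k=\chi(-1)$,*

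$$\mathcal C_k(q)=M_k(q)+O\Big(\min\big\{(\log q)^{\frac52+\varepsilon},\ \tau(q)^{-\delta}(\log q)^4\big\}\Big)\tag{1.4}$$

*for any $\varepsilon>0$. The implied constant depends only on $\varepsilon$ and $k$.*

COROLLARY 1.2. *Fix $k$. As $q\to\infty$ through all odd squarefree numbers with $\chi(-1)=i^k$,*

$$\mathcal C_k(q)\sim\frac83\Big(\frac{\phi(q)}q\log q\Big)^3.\tag{1.5}$$

*Moreover the sum of $L_f^3(\frac12,\chi)$ over the primitive forms of weight $k$ and level dividing $q$ is $O(q\log^6q)$.*

So prime factors of $q$ turn out to help. If $\omega(q)\geqslant A\log\log q$ with $A$ large, the error in (1.4) tends to zero, and every lower order term of $M_k(q)$ is confirmed. In this range there is also room for a small amplifier, which was tried without success in [CI].

THEOREM 1.3. *There is an absolute constant $\delta>0$ such that every primitive cusp form $f$ of weight $k\geqslant12$ and level dividing $q$ satisfies*

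$$L_f(\tfrac12,\chi)\ll\tau(q)^{-\delta}q^{\frac13}(\log q)^{\frac73}.\tag{1.6}$$

*The implied constant depends only on $k$.*

This is $o(q^{1/3})$ once $\omega(q)\geqslant A\log\log q$. It saves a factor $\exp(c\log q/\log\log q)$ over $q^{1/3}$ when $\omega(q)\gg\log q/\log\log q$.

One would most like to have (1.4) with an error $O(q^{-\delta})$. We have not achieved this, and we do not lower the exponent $\frac13$. For prime $q$ we obtain only the leading term. We do not treat Maass forms or the weights $k<12$.

We now describe the method. The dual moment is an average over $\psi\pmod q$ of four character sums times a normalized sum $\mathfrak g(\psi)$, essentially the $g(\chi,\psi)/q$ of [CI]. Whether $\mathfrak g(\psi)$ correlates with $|L(\frac12,\psi)|^4$ was asked by P. Xi [Xi]. We regard the $\mathfrak g(\psi)$ as the eigenvalues of a matrix $\kappa$, and we estimate traces of high powers of averages of its conjugates. This is done twice.

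First we show that $\kappa$ has small norm on intervals only slightly shorter than $q$. The trace shows that there are few large singular values, while multiplication by small primes turns one large singular value into many. This removes the extra logarithm. Playing a trace against a multiplicity is an idea familiar from Sarnak and Xue [SX]. Traces of high powers were applied to bilinear forms with Kloosterman sums by A. Pascadi [Pa].

Secondly we show that the fourth moment does not concentrate where $|\mathfrak g(\psi)|$ is large. At each prime the mean of $|\mathfrak g|^\sigma$ is below $1$ for $0<\sigma<2$, and a quartic majorant detects this, as in [EMS]. To exploit it through Hölder's inequality, one must evaluate the fourth moment against weights depending on a divisor $d$ of $q$ which is *larger* than $q^{1/2}$. Mean square spectral estimates stop at $q^{1/2}$; compare [Iw] for $\zeta(s)$. We write the moment as a sum over Hecke points, in the spirit of [Ve] and [FKM]. We then reach $d=q^{3/5}$ by interpolating the spectral gap to a high Schatten norm.

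Throughout, $\delta$ and $C$ denote small and large positive absolute constants, not always the same. We write $d^\times y=dy/y$ and $\nu(r)=\prod_{p|r}(p+1)$. For a matrix $X$, $\|X\|$ is the operator norm and $\|X\|_n=(\operatorname{tr}|X|^n)^{1/n}$.

## 2. Reduction to a sum over matrices

Put $\eta(x)=(2\pi x)^{k/2}e^{-2\pi x}/\Gamma(\frac k2)$ and

$$\theta_f(y)=\sum_{n\geqslant1}\lambda_f(n)\chi(n)n^{-\frac12}\eta(ny/q).$$

The Mellin transform of $\theta_f$ is $\gamma(s)L_f(\frac12+s,\chi)$, which is even in $s$ by [CI, (4.5)]. Hence $\theta_f(1/y)=\theta_f(y)$. The function

$$\mathcal T(y)=\sum_{f\in\mathcal F}\omega_f\theta_f(y_1)\theta_f(y_2)\theta_f(y_3)$$

is therefore invariant under permuting and inverting the $y_i$, and

$$\mathcal C_k(q)=2\iiint_{y_3\geqslant1}\mathcal T(y)\,d^\times y.\tag{2.1}$$

We use the following form of the twisted second moment formula of Bykovskii ([By], [BH]).

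LEMMA 2.1. *Let $(n,q)=1$, $u=\sqrt{y_1/y_2}$, $v=\sqrt{y_1y_2}$ and $b_k=\frac12\Gamma(k)\Gamma(\frac k2)^{-2}$. Then*

$$\sum_f\omega_f\lambda_f(n)\chi(n)\theta_f(y_1)\theta_f(y_2)=b_kn^{\frac{k-1}2}\sum_{ad-bc=n}\frac{\rho(a,b,c,d)}{\big(au+d/u+i(cv-b/v)\big)^k},\tag{2.2}$$

*where*

$$\rho(a,b,c,d)=\frac{\chi(ad-bc)}q\sum_{x\,(\mathrm{mod}\,q)}\chi\big(x(ax-b)(d-cx)\big).$$

*Proof.* Applying $T_n$ to the reproducing kernel of $S_k(\Gamma_0(q))$ gives

$$\sum_f\lambda_f(n)f(z)\overline{f(w)}=\frac{k-1}{8\pi}(2i)^kn^{\frac{k-1}2}\sum_{a'd'-qb'c=n}\big(a'z+b'-\bar w(qcz+d')\big)^{-k}.$$

Take $z=(x+iy_1)/q$ and $w=(x'+iy_2)/q$ with $x,x'\in\mathbb Z$. Substitute

$$a=a'-cx',\qquad d=d'+cx,\qquad b=a'x+qb'-cxx'-d'x'.$$

Then $(a,b,c,d)$ runs over the solutions of $ad-bc=n$ with $(d-cx)x'\equiv ax-b\pmod q$. The bracket becomes $iq^{-1}(ay_1+dy_2+i(cy_1y_2-b))$.

Now multiply by $\chi(xx')/q$ and sum over $x,x'\pmod q$. On the left this twists both copies of $f$ by $\chi$. On the right the congruence forces $(d-cx,q)=1$, because $(n,q)=1$, and so it determines $x'$. Collecting the constants gives (2.2). □

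The weight $\rho$ is multiplicative in $q$, and so is the kernel

$$\kappa(x,y)=\kappa_q(x,y)=\frac{\chi(x-y)}q\sum_{z\,(\mathrm{mod}\,q)}\chi\big(z(z-x)(z-y)\big).\tag{2.3}$$

For a prime $p$ we have

$$\rho_p(a,b,c,d)=\chi_p(-1)\kappa_p(ad,bc)+\mathbf 1_{p|(b,c),\ p\nmid ad}+\chi_p(-1)\mathbf 1_{p|(a,d),\ p\nmid bc}.\tag{2.4}$$

Indeed both sides vanish if $p\,|\,ad-bc$, so suppose not. If $p\nmid ac$, put $z=acx$. If $p|c$ the left side is $R(b;p)/p$, and if $p|a$ it is $\chi_p(-1)R(d;p)/p$, where $R$ is the Ramanujan sum. These values agree with the right side, since $\kappa_p(0,y)=-1/p$ for $p\nmid y$ and $\kappa(y,x)=\chi(-1)\kappa(x,y)$.

Clearly $\kappa(tx,ty)=\kappa(x,y)$ for $(t,q)=1$. Hence for $(xy,q)=1$

$$\kappa(x,y)=\frac1{\phi(q)}\sum_{\psi\,(\mathrm{mod}\,q)}\mathfrak g(\psi)\psi(x)\bar\psi(y),\qquad\mathfrak g(\psi)=\sum_t\kappa(1,t)\psi(t).\tag{2.5}$$

The same definitions make sense over any finite field $\mathbb F$ of odd order. The following facts are proved in §9.

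LEMMA 2.2. (i) *Over $\mathbb F$ we have $|\mathfrak g(\psi)|\leqslant2$ for all $\psi$, $|\mathfrak g(\psi_0)|\leqslant2/|\mathbb F|$ for the trivial character, and $\|\kappa\|\leqslant3$.*

(ii) *Conjugation by the additive Fourier transform carries $\kappa$ to $\chi(-1)\kappa$.*

(iii) *As $p\to\infty$, the means of $|\mathfrak g(\psi)|^2$ and $|\mathfrak g(\psi)|^4$ over $\psi\pmod p$ tend to $1$ and $2$.*

Write the right side of (2.2) as $\mathcal D_n+\mathcal S_n$, according as $abcd=0$ or not. Multiplying by $n^{-1/2}\eta(ny_3/q)$ and summing over $n$, we obtain

$$\mathcal T(y)=\mathcal D(y)+\mathcal S(y).\tag{2.6}$$

## 3. Evaluation of the degenerate terms

LEMMA 3.1. *We have $\mathcal D(y)\ll1$ for all $y$, and*

$$2\iiint_{y_3\geqslant1}\mathcal D(y)\,d^\times y=M_k(q)+O(q^{-\frac13}).\tag{3.1}$$

*Proof.* Change $(a,b,c,d)$ into $(b,-a,d,-c)$ and $y_1$ into $1/y_1$. This multiplies $\rho$ by $\chi(-1)$ and the bracket in (2.2) by $i$, so it preserves each term. Thus $\mathcal D_n(y_1,y_2)=\mathcal D'_n(y_1,y_2)+\mathcal D'_n(1/y_1,y_2)$, where $\mathcal D_n'$ collects the terms with $bc=0$.

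We have $\rho=R(b;q)/q$ if $c=0$, and $\rho=R(c;q)/q$ if $b=0$. By Poisson's formula

$$\beta(x):=\sum_b\frac{R(b;q)}q\Big(1-\frac{ib}x\Big)^{-k}=\frac1{\Gamma(k)}\sum_{\substack{h\geqslant1\\(h,q)=1}}\frac1h\Big(\frac{2\pi hx}q\Big)^ke^{-2\pi hx/q}.$$

So $\beta(x)\ll1$ and $\beta(0)=\phi(q)/q$, and the Mellin transform of $\beta$ is $\tilde\beta(s)=(q/2\pi)^sZ(s)\Gamma(k+s)/\Gamma(k)$. With $t=au+d/u$ we get

$$\mathcal D_n'=2b_kn^{\frac{k-1}2}\sum_{ad=n,\ a>0}t^{-k}\big(\beta(tv)+\beta(t/v)-\beta(0)\big).\tag{3.2}$$

These terms contribute to $\mathcal D(y)$ at most a constant times

$$\sum_{a,d\geqslant1}\frac1{ad}\,\eta\Big(\frac{ady_3}q\Big)\Big(u\sqrt{a/d}+u^{-1}\sqrt{d/a}\Big)^{-k}.$$

This is $O(1)$, as one sees by splitting $a$ and $d$ into dyadic segments. The first assertion follows.

For the second, note that $d^\times y_1d^\times y_2=2\,d^\times u\,d^\times v$. The integral over $v$ of the last bracket in (3.2) is $2\operatorname{Res}_{s=0}t^{-s}\tilde\beta(s)/s$. Also $\int t^{-z}d^\times u=\frac12n^{-z/2}\Gamma(\frac z2)^2/\Gamma(z)$. Therefore

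$$\iint\mathcal D_n\,d^\times y_1d^\times y_2=\frac{4\tau(n)}{\sqrt n}\operatorname*{Res}_{s=0}\frac{\gamma(s)^2Z(2s)}{sn^s}.\tag{3.3}$$

Summing over $n$, we find that the left side of (3.1) is

$$8\operatorname*{Res}_{s=0}\frac{\gamma(s)^2Z(2s)}s\,\frac1{2\pi i}\int_{(1)}\gamma(w)Z(s+w)^2\frac{dw}w.$$

Moving the integration to $\operatorname{Re}w=-\frac12$ gives (3.1). □

Since $\sum_{p|q}p^{-1}(\log p)^j\ll(\log\log q)^j$ for $j\geqslant1$, computing the residues in (1.3) yields

$$M_k(q)=\frac83\Big(\frac{\phi(q)}q\log q\Big)^3\Big(1+O\Big(\frac{\log\log q}{\log q}\Big)\Big).\tag{3.4}$$

## 4. Estimation of the dual sum

We rely on two propositions, whose proofs occupy §§6–9. Both hold for any odd squarefree $q>1$. A star restricts a sum to primitive characters.

PROPOSITION 4.1. *Let $(\ell,q)=1$, and let $\xi$ be a function of period $\ell$ with $|\xi|\leqslant1$. Let $w$ be smooth and supported in $[\frac12,2]$, with $|w|\leqslant1$ and $|w'|\leqslant T$, where $T\geqslant1$. For $N>0$ put $S(\psi)=N^{-1/2}\sum_nw(n/N)\xi(n)\psi(n)$. Then*

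$$\frac1{\phi(q)}\sideset{}{^*}\sum_{\psi\,(\mathrm{mod}\,q)}|\mathfrak g(\psi)|\,|S(\psi)|^4\ll\ell^2T\Big(1+\frac{N^2}q\Big)^{\frac32}\tau(q)^{-\delta}\log q.\tag{4.1}$$

PROPOSITION 4.2. *Let $H\geqslant(\log q)^5$ be an integer. For any complex $\alpha_m,\beta_m$ supported on $0<|m|\leqslant qH^{-3}$,*

$$\sum_m\sum_n\alpha_m\beta_n\kappa(m,n)\ll(\log q)^{5\omega(q)}\exp\Big(-\frac{(\log H)^2}{60\log q}\Big)\|\alpha\|\,\|\beta\|.\tag{4.2}$$

Fix a smooth $w_0\geqslant0$, supported in $[\frac12,2]$, with $\sum_{j\in\mathbb Z}w_0^2(2^jx)=1$.

COROLLARY 4.3. *If $w(x)=w_0(x)x^{it}$ and $T=1+|t|$, then the left side of (4.1) is $O(\ell^CT^{5/2}\tau(q)^{-\delta}\log q)$ for every $N>0$.*

*Proof.* This is immediate if $N^2\leqslant qT$. Otherwise Poisson's formula modulo $q\ell$ gives

$$|S(\psi)|=\Big(\frac\ell{N'}\Big)^{\frac12}\Big|\sum_{h\neq0}\hat w(h/N')\xi'(h)\bar\psi(h)\Big|,\qquad N'=\frac{q\ell}N\leqslant\ell\sqrt{q/T}.$$

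Here $\xi'$ has period $\ell$, is bounded by $1$, and does not depend on $\psi$. The second derivative test and partial integration show that $\hat w(x)$ and $\hat w'(x)$ are $O(T^{-1/2}(1+|x|/T)^{-10})$.

Split the sum smoothly into ranges $|h|\asymp JN'$, with $J$ a power of $2$. Apply (4.1) to each range and use Minkowski's inequality. It remains to observe that

$$\sum_J\Big(\frac JT\Big)^{\frac12}\Big(1+\frac JT\Big)^{-10}(1+J)^{\frac14}\Big(1+\frac{J^2}T\Big)^{\frac38}\ll T^{\frac58}.\qquad\square$$

For $(\ell,q)=1$ let $\mathcal S(y;\ell)$ be the part of $\mathcal S(y)$ with $\ell\,|\,n$. Put $y^*=\max(y,1/y)$ and

$$\Delta=(\log q)^{\frac12}(\log\log q)^2.$$

LEMMA 4.4. *For $y_3\geqslant1/\ell$ we have*

$$\mathcal S(y;\ell)\ll\ell^C\tau(q)^{-\delta}(\log q)\big(1+y_1^*y_2^*y_3/q\big)^{-1}.\tag{4.3}$$

*If $\omega(q)\leqslant A\log\log q$ and $y_3\geqslant e^\Delta$, then*

$$\mathcal S(y)\ll_A(\log q)^{-10}.\tag{4.4}$$

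*Proof.* Put $Y=q/y_3$ and $(A_1,A_2,A_3,A_4)=\sqrt Y(1/u,v,1/v,u)$. Then

$$\mathcal S(y;\ell)=\frac1Y\sum_{\substack{abcd\neq0\\\ell|ad-bc}}\rho(a,b,c,d)\,\Omega\Big(\frac a{A_1},\frac b{A_2},\frac c{A_3},\frac d{A_4}\Big).$$

Here, with $D=x_1x_4-x_2x_3$ and $E=x_1+x_4+i(x_3-x_2)$, we have $\Omega(x)=b_kD^{k/2-1}\eta(D)E^{-k}$ if $D>0$, and $\Omega(x)=0$ otherwise. On the support $|E|^2=|x|^2+2D\geqslant|x|^2$, so $\Omega(x)\ll(1+|x|)^{-12}$.

We first separate the variables. Let $\partial_i=x_i\,\partial/\partial x_i$. The operators $\partial_1-\partial_4$ and $\partial_2-\partial_3$ kill $D$, and $\sum\partial_i$ doubles it. So these three can be applied any number of times without changing the bound for $\Omega$. Each of up to four applications of $\partial_1$ costs a factor $(1+|x|)^2$.

Split $\mathcal S(y;\ell)$ into pieces $\mathcal S_X$ by fixing the signs of the $x_i$ and inserting $\prod w_0^2(|x_i|/X_i)$, where the $X_i$ are powers of $2$. Write $|X|=\max X_i$. The Mellin transform of $\Omega(\pm X_ix_i)\prod w_0(x_i)$ satisfies

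$$\tilde\Omega(\mathbf t)\ll(1+|X|)^{-4}(1+|t_1|)^{-4}\Big(1+|t_1-t_4|+|t_2-t_3|+\Big|\sum t_i\Big|\Big)^{-10}.$$

Hence $\int|\tilde\Omega(\mathbf t)|(1+|\mathbf t|)^{5/2}d\mathbf t\ll(1+|X|)^{-4}$, and

$$\mathcal S_X\ll\frac{(X_1X_2X_3X_4)^{1/2}}{(1+|X|)^4}\ \sup_{\mathbf t}\frac{|\mathcal Q(\mathbf t)|}{(1+|\mathbf t|)^{5/2}}.\tag{4.5}$$

In this formula $N_i=A_iX_i$, $w_i(x)=w_0(x)x^{it_i}$ and

$$\mathcal Q(\mathbf t)=(N_1N_2N_3N_4)^{-\frac12}\sum_{\ell|ad-bc}\rho(a,b,c,d)\,w_1\Big(\frac{\pm a}{N_1}\Big)w_2\Big(\frac{\pm b}{N_2}\Big)w_3\Big(\frac{\pm c}{N_3}\Big)w_4\Big(\frac{\pm d}{N_4}\Big).$$

The first factor in (4.5), summed over $|X|\geqslant z$, is $O((1+z)^{-2})$.

To prove (4.3), let $\kappa^*$ be the part of (2.5) coming from primitive $\psi$, and write $\rho_p=\chi_p(-1)\kappa_p^*(ad,bc)+\rho_p^0$. By (2.4) and Lemma 2.2(i) we have $\rho_p^0=\sum_Ic_I\mathbf 1_I$. Here $I$ runs over subsets of the four variables, $\mathbf 1_I$ requires $p$ to divide those in $I$, and $c_I\ll\min(1,p^{|I|-2})$. Thus

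$$\sum_I|c_I|p^{-|I|/2}\ll p^{-1},\qquad\sum_I|c_I|p^{-|I|}\ll p^{-2}.\tag{4.6}$$

Expand $\rho=\sum_{q'r=q}\pm\kappa^*_{q'}\rho^0_r$. We estimate the term $q'=1$ trivially, before separating the variables. By the second bound in (4.6) it contributes to $\mathcal S_X$ at most $q^{\varepsilon-2}YX_1X_2X_3X_4(1+|X|)^{-12}$, and $Y\leqslant\ell q$.

For $q'>1$ we use (4.5). Take out of the variables the divisors imposed by the $\mathbf 1_I$, and split the variables into classes modulo $\ell$. What remains is an average, over primitive $\psi\pmod{q'}$, of $\mathfrak g(\psi)$ times four sums of the type in Corollary 4.3. By Hölder's inequality and the first bound in (4.6), these terms contribute to $\mathcal Q(\mathbf t)$

$$\ll\ell^C(1+|\mathbf t|)^{\frac52}\log q\sum_{r|q}\frac{C^{\omega(r)}}r\tau(q/r)^{-\delta}\ll\ell^C(1+|\mathbf t|)^{\frac52}\tau(q)^{-\delta/2}\log q.$$

Altogether, after renaming $\delta$,

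$$\mathcal S_X\ll\ell^C\tau(q)^{-\delta}(\log q)(X_1X_2X_3X_4)^{\frac12}(1+|X|)^{-4}.\tag{4.7}$$

The piece $\mathcal S_X$ is empty unless $2|X|\geqslant1/\min A_i=(y_1^*y_2^*y_3/q)^{1/2}$. Summing over $X$ gives (4.3).

To prove (4.4) we may assume that $q$ is large and, by (4.7), that $|X|\leqslant e^{\Delta/8}$. Then $|ad|$ and $|bc|$ are at most $M=4qe^{-3\Delta/4}$. This time expand $\rho$ by (2.4) itself. There are $3^{\omega(q)}$ terms, indexed by $q=q'r_1r_2$, in which $r_1|(a,d)$ and $r_2|(b,c)$.

Each term of $\mathcal Q(\mathbf t)$ is a bilinear form $\sum\alpha_m\beta_n\kappa_{q'}(m,n)$ in $m=ad$ and $n=bc$. Put $r=r_1r_2$. The mean square of the divisor function gives $\|\alpha\|\|\beta\|\ll r^{-1}\log^3q$.

If $r>e^{\Delta/4}$, reduce $m$ and $n$ modulo $q'$ and use $\|\kappa_{q'}\|\leqslant3^{\omega(q)}$. The form is then

$$\ll3^{\omega(q)}(1+M/q')\,r^{-1}\log^3q\ll3^{\omega(q)}e^{-\Delta/4}\log^3q.$$

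If $r\leqslant e^{\Delta/4}$, Proposition 4.2 applies to the modulus $q'$ with $H=[e^{\Delta/7}]$. It saves $\exp(c(\log\log q)^4)$, while the losses are $\exp(O_A((\log\log q)^2))$. This proves (4.4). □

## 5. Evaluation of the cubic moment – Conclusion

By (2.1), (2.6) and (3.1),

$$\mathcal C_k(q)=M_k(q)+2\iiint_{y_3\geqslant1}\mathcal S(y)\,d^\times y+O(q^{-\frac13}).$$

By (4.3) the integral is $O(\tau(q)^{-\delta}\log^4q)$. This is $O(1)$ if $\omega(q)>A\log\log q$ for a suitable absolute $A$. To prove the other bound in (1.4) we may therefore use (4.4).

The region $y_1^*y_2^*y_3>q^2$ is negligible by (4.3). The rest has volume $O(\log^3q)$, and we divide it into three parts.

1. The part with $y_3\geqslant e^\Delta$ contributes $O(1)$, by (4.4).
2. The part with $y_1^*,y_2^*,y_3<e^\Delta$ contributes $O(\Delta^3\log q)$, by (4.3).
3. The remaining part has volume $O(\Delta\log^2q)$. Suppose there that $y_1^*\geqslant e^\Delta$, the case of $y_2^*$ being the same. Put $y'=(y_3,y_2,y_1^*)$. Since $\mathcal T(y)=\mathcal T(y')$, we have $\mathcal S(y)=\mathcal S(y')+\mathcal D(y')-\mathcal D(y)\ll1$, by (4.4) and Lemma 3.1.

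The total is $O((\log q)^{5/2+\varepsilon})$, which proves Theorem 1.1.

Now (1.5) follows from (3.4), because $\phi(q)/q\gg1/\log\log q$. The basis $\mathcal F$ can be chosen to contain a multiple of each primitive form $f$ of level dividing $q$. For these the Rankin–Selberg formula (see [ILS, §2]) gives

$$\omega_f^{-1}\ll\nu(q)L(1,\operatorname{sym}^2f)\ll\nu(q)\log^3q.\tag{5.1}$$

All the central values are nonnegative (see [CI, (1.5)]), and $\nu(q)\phi(q)\leqslant q^2$. This gives the rest of Corollary 1.2.

We turn to Theorem 1.3, where we may assume $i^k=\chi(-1)$, since otherwise the value is zero. Let $(\ell,q)=1$ and $\ell\leqslant q$. By the Hecke relations

$$\chi(\ell)\lambda_f(\ell)\theta_f(y)=\sum_{st=\ell}\sqrt{\frac ts}\ \sum_{t|n}\frac{\lambda_f(n)\chi(n)}{\sqrt n}\,\eta\Big(\frac{nsy}{tq}\Big).$$

Use this in the variable $y_3$. Apply (3.3) to the degenerate terms, and (4.3) to $\mathcal S(y_1,y_2,sy_3/t;t)$. We get

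$$\sum_{f\in\mathcal F}\omega_f\lambda_f(\ell)L_f^3(\tfrac12,\chi)\ll\frac{\tau^2(\ell)}{\sqrt\ell}\log^3q+\ell^C\tau(q)^{-\delta}\log^4q.\tag{5.2}$$

Let $f_0$ be the given form. Put $L=\tau(q)^{\delta/8C}$, and let $\mathcal P$ be the set of primes in $[L,2L]$ which do not divide $q$. By Corollary 1.2 we may assume that $\omega(q)$ is large, and then $|\mathcal P|\gg L/\log L$. Take the amplifier of [DFI],

$$\sum_{j=1,2}\Big(\sum_{p\in\mathcal P}\operatorname{sgn}\lambda_{f_0}(p^j)\,\lambda_f(p^j)\Big)^2.$$

It is nonnegative, and it is $\gg|\mathcal P|^2$ at $f_0$. It expands into $O(|\mathcal P|)$ terms $\lambda_f(1)$ and $O(|\mathcal P|^2)$ terms $\pm\lambda_f(\ell)$ with $L^2\leqslant\ell\leqslant16L^4$ and $\tau(\ell)\leqslant9$. By (5.2) and positivity,

$$\omega_{f_0}L^3_{f_0}(\tfrac12,\chi)\ll|\mathcal P|^{-1}\log^3q+\tau(q)^{-\delta/2}\log^4q.$$

The left side is also $O(\log^3q)$ by Theorem 1.1. The geometric mean of the two bounds is $O(\tau(q)^{-\delta}(\log q)^{7/2})$ with a new $\delta$. Together with (5.1) this gives (1.6).

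It remains to prove Propositions 4.1 and 4.2.

## 6. Bilinear forms with $\kappa$

Put $\kappa^P(x,y)=\kappa(x-P,y-P)$. The following estimate is proved in §9.

LEMMA 6.1. *Let $P_1,\dots,P_n\in\mathbb F_p$. Suppose there are six consecutive terms each of which occurs only once in the list. Then $|\operatorname{tr}(\kappa_p^{P_1}\cdots\kappa_p^{P_n})|\leqslant(4n)^{4n}$.*

We also need to know that coincidences are rare. We state this generally enough for use in §8.

Let $d|q$. Let $(P_h,Q_h)$ be finitely many pairs of points of $\mathbb P^1(\mathbb Z/d\mathbb Z)$, with weights $c_h\geqslant0$. Given $\mathbf h=(h_1,\dots,h_n)$, call the index $j$ *isolated modulo $p$* if $P_{h_j}\not\equiv P_{h_i},Q_{h_i}\pmod p$ for all $i\neq j$. Let $s(\mathbf h)$ be the product of the primes $p|d$ modulo which at least $n/6$ indices are not isolated.

LEMMA 6.2. *Let $1<H\leqslant q$ and $n\geqslant24\log q/\log H$. Suppose that for all $s|d$ and all $P$*

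$$\sum_{P_h\equiv P\,(\mathrm{mod}\,s)}c_h\leqslant\frac B{\min(s,H)}.\tag{6.1}$$

*Then $\sum_{\mathbf h}c_{h_1}\cdots c_{h_n}s(\mathbf h)\leqslant B^n(2n)^{n\omega(d)}$.*

*Proof.* Let $s_-$ be the product of the primes modulo which at least $n/12$ indices $j$ have a coincidence with some $i<j$. Define $s_+$ likewise with $i>j$. Then $s(\mathbf h)\leqslant s_-s_+\leqslant\frac12(s_-^2+s_+^2)$. By symmetry it suffices to treat $s_-^2$.

For each $p|s_-$, record these indices $j$ and one coincidence for each. There are at most $(2n)^{n\omega(d)}$ possible records, counting the choice of $s_-$. Given the record, $P_{h_j}$ is determined by $h_1,\dots,h_{j-1}$ modulo some $s_j|d$, and $\prod s_j\geqslant s_-^{n/12}$.

Sum over $h_n,h_{n-1},\dots,h_1$ in turn, using (6.1). Since $\min(s_j,H)\geqslant s_j^{\log H/\log q}\geqslant s_j^{24/n}$, the tuples with a given record have total weight at most $B^ns_-^{-2}$. □

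*Proof of Proposition 4.2.* We may assume that $q$ is large, $H^3\leqslant q$ and $\|\alpha\|=\|\beta\|=1$. Consider the matrix on $\mathbb Z/q\mathbb Z$

$$V(x,y)=\kappa(x,y)\,\frac1H\sum_{P=1}^He\Big(\frac{P(x-y)}q\Big).$$

By Lemma 2.2(ii) it is unitarily equivalent to $\pm H^{-1}\sum_P\kappa^P$. Also $V^*=\pm V$, so $\|V\|_n^n=|\operatorname{tr}V^n|$ for even $n$. Let $n$ be the least multiple of $6$ with $n\geqslant24\log q/\log H$. Then $n\leqslant30\log q/\log H$.

Expand $\operatorname{tr}V^n$, and factor each term over the primes $p|q$. If fewer than $n/6$ indices fail to be isolated modulo $p$, Lemma 6.1 applies. Otherwise the local trace is at most $3^np$. Lemma 6.2, with $Q_h=\infty$ and $B=2$, now gives

$$\|V\|_n\leqslant2(4n)^{5\omega(q)}\leqslant2(\log q)^{5\omega(q)}.\tag{6.2}$$

Let $t$ run over the primes $t\leqslant H$ which do not divide $q$. Their number $J$ is at least $2H^{1/2}\log q$. Define vectors $\alpha^{(t)},\beta^{(t)}$, supported on multiples of $t$, by $\alpha^{(t)}_{tm}=\alpha_m$ and $\beta^{(t)}_{tm}=\beta_m$. They live on $|x|\leqslant qH^{-2}$, where $e(Px/q)=1+O(1/H)$. Since $\kappa$ is homogeneous, the form $\mathcal B$ in (4.2) satisfies

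$$\mathcal B=(\alpha^{(t)})^\top V\beta^{(t)}+O(3^{\omega(q)}/H)$$

for every $t$. Averaging over $t$, we get $\mathcal B=J^{-1}\operatorname{tr}(VX)+O(3^{\omega(q)}/H)$ with $X=\sum_t\beta^{(t)}(\alpha^{(t)})^\top$.

Clearly $\|X\|_1\leqslant J$. A nonzero $x$ with $|x|\leqslant q$ has at most $2\log q$ prime factors. So Cauchy's inequality gives $\|\sum z_t\alpha^{(t)}\|^2\leqslant2\log q\sum|z_t|^2$, and likewise for $\beta$. Hence $\|X\|\leqslant2\log q$. By Hölder's inequality

$$J^{-1}|\operatorname{tr}(VX)|\leqslant\|V\|_n\Big(\frac{2\log q}J\Big)^{1/n}\leqslant\|V\|_nH^{-1/2n}.$$

Together with (6.2) this proves (4.2). □

## 7. The weighted fourth moment

We begin the proof of Proposition 4.1 with a majorant. By Taylor's formula

$$m(s):=1+\tfrac56(s-1)-\tfrac1{80}(s-1)^2\geqslant s^{\frac56}\qquad(0\leqslant s\leqslant4).$$

Let $U_p$ be the matrix on $\mathbb P^1(\mathbb F_p)$ which equals $\kappa_p(x,y)$ for $x,y\neq0,\infty$ and vanishes elsewhere. Put $A_p=m(U_p^*U_p)$, so that $0\leqslant A_p\leqslant4$. Each character $\psi$ is an eigenvector of $A_p$, with eigenvalue $m(|\mathfrak g(\psi)|^2)\geqslant|\mathfrak g(\psi)|^{5/3}$.

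The diagonal entries of $A_p$ at $0$ and $\infty$ are $m(0)<\frac16$. The others equal the mean $\mu_p$ of $m(|\mathfrak g(\psi)|^2)$. By Lemma 2.2(iii), $\mu_p\to\frac{79}{80}$.

The group $\mathrm{GL}_2$ permutes the projective line, and we write $X^h=h^{-1}Xh$. Let $E_p$ be the average of $A_p^h$ over $h\in\mathrm{SL}_2(\mathbb F_p)$, and put $W_p=A_p-E_p$. The action is doubly transitive, so $E_p$ is a combination of the identity and the all-ones matrix. Computing $\langle A_p1,1\rangle$ and $\operatorname{tr}A_p$, we find that its eigenvalue is $m(0)+O(1/p)$ on constants and $\mu_p+O(1/p)$ on their complement.

Put $\mu=0.99$. There is then a $p_0$ such that

$$0\leqslant E_p\leqslant\mu,\qquad A_p(x,x)\leqslant\mu\qquad(p>p_0).\tag{7.1}$$

For squarefree $d$, let $A_d,E_d,W_d$ be the tensor products over $p|d$.

Take the primes $p|q$ with $p_0<p\leqslant q^{0.001}$. These are all but boundedly many of the prime factors of $q$. Distribute them among five products $q_1,\dots,q_5$, always multiplying the smallest, so that $q_i\leqslant q_jq^{0.001}$ for all $i,j$.

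Let $d$ run over the five products of three cyclically consecutive $q_i$. Then $d\leqslant q^{0.603}$ and $|\mathfrak g(\psi)|\ll\prod_d|\mathfrak g(\psi_d)|^{1/3}$, where $\psi_d$ is the component of $\psi$ modulo $d$. We shall prove that

$$\mathcal M_d:=\frac{N^2}{\phi(q)}\sideset{}{^*}\sum_\psi|\mathfrak g(\psi_d)|^{\frac53}|S(\psi)|^4\ll\ell^2T\mu^{\omega(d)}\mathcal L\,\frac{\nu(r)}r,\tag{7.2}$$

where $r=q/d$ and $\mathcal L=N^2(1+N^2/q)\log(2+N)$. This implies (4.1) by Hölder's inequality, because $\nu(q)/q\ll\tau(q)^\varepsilon$.

*Passage to lattices.* Let $G=\mathrm{SL}_2(\mathbb R)$ and $\Gamma=\mathrm{SL}_2(\mathbb Z)$. Let $\mathrm M(r)$ be the set of integral matrices of determinant $r$, and write $\tilde h=h/\sqrt{\det h}$. Put $\Phi(v)=w(v_1/N)\overline{w(v_2/N)}$. For $g\in G$ and $c\in(\mathbb Z/\ell\mathbb Z)^2$ define

$$F_c(g)=\sum_{\substack{u\equiv c\,(\mathrm{mod}\,\ell)\\(u_1,u_2,d)=1}}\Phi(\sqrt r\,gu)\,\delta_{[u]},\qquad\Xi(g)=\sum_cF_c(g)F_c(g)^*.$$

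Here $\delta_{[u]}$ is the basis vector of $\ell^2(\mathbb P^1(\mathbb Z/d\mathbb Z))$ at $(u_1:u_2)$. Note that $\Xi\geqslant0$ and $\Xi(g\gamma)=\Xi(g)^\gamma$ for $\gamma\in\Gamma$.

We have $N|S(\psi)|^2=\sum_v\Phi(v)\xi(v_1)\bar\xi(v_2)\psi(v_1)\bar\psi(v_2)$. For primitive $\psi_r$, the factor $\psi_r(v_1)\bar\psi_r(v_2)$ is the sum of $\psi_r(x)$ over those $x\pmod r$ for which $v_1\equiv xv_2$. This congruence defines a lattice $h\mathbb Z^2$ with $h\in\mathrm M(r)$.

After this substitution, extend the sum to all $\psi_r$ and use orthogonality. Bound the sum over $\psi_d$ by the quadratic form of $A_d$. Remove $\xi$ by Cauchy's inequality over the $\ell^2$ classes $c$, and include all lattices of index $r$ by positivity. This gives

$$\mathcal M_d\leqslant\ell^2\sum_{h\in\mathrm M(r)/\Gamma}\operatorname{tr}\big(A_d^h\,\Xi(\tilde h)\big).\tag{7.3}$$

*Counting.* Let $\lambda(g)$ be the length of a shortest nonzero vector $gu_0$ of $g\mathbb Z^2$. A vector $v\in\mathbb Z^2$ lies in $\sum_{s|(v_1,v_2,r)}s$ lattices of index $r$. Summing over $0<|v|\leqslant x\sqrt r$, we get

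$$\#\{h\in\mathrm M(r)/\Gamma:\ \lambda(\tilde h)\leqslant x\}\ll x^2\nu(r).\tag{7.4}$$

Put $R=4N/\sqrt r$. Let $\mathcal N(g)$ count the pairs of nonzero $u,u'$ with $|gu|,|gu'|\leqslant R$ and $d\,|\det(u,u')$. Then $\operatorname{tr}\Xi(g)\leqslant\mathcal N(g)$. Write $\mathcal N=\mathcal N_0+\mathcal N_1$, where $\mathcal N_0$ counts the pairs with both vectors in $\mathbb Zu_0$. We claim that

$$\mathcal N_0(g)\ll R^2\lambda(g)^{-2}\mathbf 1_{\lambda(g)\leqslant R},\qquad\mathcal N_1(g)\ll\mathcal L/r.\tag{7.5}$$

The first bound is clear. For the second, let $u$ be a multiple of a primitive vector $u^*\neq\pm u_0$. There are $O(R/|gu^*|)$ such multiples. The determinant takes $O(1+R^2/d)$ values, and each value leaves $O(R/|gu^*|)$ choices for $u'$. Finally $|gu^*|\gg1$, and there are $O(x^2)$ such $u^*$ with $|gu^*|\leqslant x$. This proves (7.5).

Since $\lambda(\tilde h)\geqslant r^{-1/2}$, (7.4) and (7.5) give

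$$\sum_h\mathcal N(\tilde h)\ll\mathcal L\,\nu(r)/r.\tag{7.7}$$

*Smoothing.* Put

$$n=48000,\qquad Y=q^{0.001/n}.$$

Note that $Y^{-1}q^\varepsilon\ll\mu^{\omega(d)}$ for small $\varepsilon$. Let $K$ be the characteristic function of $\{g\in G:\|g-1\|\leqslant1/10Y\}$, normalized to have integral $1$. Thus $K\ll Y^3$.

For $g$ in the support of $K$ we have $\Phi(gv)-\Phi(v)\ll T/Y$, and both terms vanish unless $|v|\leqslant4N$. Hence

$$\operatorname{tr}\Xi(g\tilde h)\leqslant\mathcal N(\tilde h),\qquad\|\Xi(g\tilde h)-\Xi(\tilde h)\|_1\ll TY^{-1}\mathcal N(\tilde h).$$

By (7.7) we may therefore replace $\Xi(\tilde h)$ in (7.3) by $\int K(g)\Xi(g\tilde h)\,dg$, with an error admissible for (7.2).

*The cusp.* Consider the terms with $\lambda(g\tilde h)\leqslant Y^{-1/2}$. By (7.4) only $O(\nu(r)/Y)$ cosets $h$ occur. Let $u_0$ belong to $\tilde h$. The multiples of $u_0$ contribute to each $F_c$ a multiple of the single vector $\delta_{[u_0]}$. So (7.1) gives

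$$\operatorname{tr}\big(A_d^h\,\Xi(g\tilde h)\big)\leqslant2\mu^{\omega(d)}\mathcal N_0(\tilde h)+2\cdot4^{\omega(d)}\mathcal N_1(\tilde h).$$

By (7.5) and (7.7) these terms are admissible.

*The bulk.* Let $\Xi^\flat$ be $\Xi$ restricted to $\lambda>Y^{-1/2}$. By (7.5), $\operatorname{tr}\Xi^\flat\ll Y\mathcal L/r$. Expand $A_d=\sum_{d'|d}W_{d'}\otimes E_{d/d'}$. The term $d'=1$ is admissible by (7.1) and (7.7).

For $d'>1$, fold the integral over $G$ onto $G/\Gamma$. The term becomes

$$\nu(r)\int_{G/\Gamma}\operatorname{tr}\big((V_r(g)\otimes E_{d/d'})\,\Xi^\flat(g)\big)\,dg\ll Y\mathcal L\,\frac{\nu(r)}r\int_{G/\Gamma}\|V_r(g)\|\,dg,$$

where

$$V_r(g)=\frac1{\nu(r)}\sum_{h\in\mathrm M(r)}K(g\tilde h^{-1})\,W_{d'}^h.\tag{7.8}$$

Thus (7.2), and with it Proposition 4.1, follows from the next lemma.

LEMMA 7.1. *For $d'|d$ with $d'>1$ we have $\int_{G/\Gamma}\|V_r(g)\|\,dg\ll Y^{-2}q^\varepsilon$.*

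## 8. Averages over Hecke points

In this section we prove Lemma 7.1. The matrix $W_p^h$ depends only on the two points $P_h=h^{-1}0$ and $Q_h=h^{-1}\infty$. The following estimate is proved in §9.

LEMMA 8.1. *Let $h_1,\dots,h_n\in\mathrm{GL}_2(\mathbb F_p)$. If some index is isolated modulo $p$, then $\operatorname{tr}(W_p^{h_1}\cdots W_p^{h_n})\ll_np^{1/2}$.*

Consider matrix valued functions on $G$ with $V(g\gamma)=V(g)^\gamma$, normed by $|||V|||_n^n=\int_{G/\Gamma}\|V(g)\|_n^n\,dg$. For squarefree $s$ prime to $d'$ put

$$(\mathsf T_sV)(g)=\frac1{\nu(s)}\sum_{h\in\Gamma\backslash\mathrm M(s)}V(g\tilde h^{-1})^h.$$

If $r=r_1r_2$, then $V_r=\mathsf T_{r_2}V_{r_1}$. The operator $\mathsf T_s$ increases neither $\sup\|V(g)\|$ nor $\int\|V(g)\|\,dg$.

Let $\mathsf E$ average a matrix over its conjugates under $\mathrm{SL}_2(\mathbb Z/d'\mathbb Z)$. The entries of $V$ lift to automorphic functions on the adelic group $\mathrm{PGL}_2$, unramified outside $d'$, and $\mathsf T_s$ is the usual Hecke average. If $\mathsf EV=0$, these functions are orthogonal to the one-dimensional representations.

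On the rest of the spectrum we have the bound $|\lambda(p)|\leqslant p^{7/64}+p^{-7/64}$ of Kim and Sarnak [KS]. So $\mathsf T_s(1-\mathsf E)$ has norm at most $\tau(s)s^{-25/64}$ for $|||\cdot|||_2$. It has norm at most $2$ for $|||\cdot|||_\infty$. The Riesz–Thorin theorem for Schatten classes gives

$$|||\mathsf T_sV|||_n\leqslant2\big(\tau^2(s)s^{-\frac{25}{32}}\big)^{1/n}\,|||V|||_n\qquad\text{if }\mathsf EV=0.\tag{8.1}$$

We choose the factorization $r=r_1r_2$ as follows.

- If $d\leqslant q^{2/5}$, put $r_1=1$ and $D=d$.
- If $d>q^{2/5}$, then every $q_i$ exceeds $q^{1/8}$, and two of them divide $r$. So $r$ has a divisor $r_1$ with $q^{0.001}\leqslant r_1\leqslant q^{0.002}$. Put $D=d^{1/2}$.

In the first case $r_2\geqslant q^{0.6}$. In the second, $r_2\geqslant q^{0.395}$ and $D\leqslant q^{0.3015}$. In both cases

$$Dr_2^{-\frac{25}{32}}\leqslant q^{-0.007}=Y^{-7n}.\tag{8.2}$$

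Write $V_{r_1}=V'+V''$, where $V'$ is the restriction to $\lambda(g)>1/Y$. Unfolding (7.8) and using (7.4) for $r_1$, we find

$$\int\|\mathsf T_{r_2}V''\|\leqslant\int\|V''\|\ll Y^{-2}q^\varepsilon.\tag{8.3}$$

Now let $\lambda(g)>1/Y$. Changing $g$ by an element of $\Gamma$, we may assume $\|g\|\ll Y$. Then $V'(g)=\sum c_hW_{d'}^h$, where $0\leqslant c_h\ll Y^3/r_1$, and only $h$ with $\|h\|\ll X:=Y\sqrt{r_1}$ occur.

Let $s|d'$. The condition $P_h\equiv P\pmod s$ puts the first row of $h$ in a lattice of index $s$. That row is $jv$, with $j|r_1$ and $v$ a primitive vector in the same lattice. The second row then has $O(X/|v|)$ possibilities. The lattice contains $O(1+x^2/s)$ primitive vectors of length at most $x$.

So there are $O(\tau(r_1)X(1+X/s))$ such $h$, and (6.1) holds with $H=\sqrt{r_1}$ and $B\ll Y^5q^\varepsilon$. We deduce that

$$\|V'(g)\|_n\ll Y^5q^\varepsilon D^{1/n}.\tag{8.4}$$

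If $r_1=1$, this is the triangle inequality. If $r_1>1$, we have $n\geqslant24\log q/\log H$. Expand $\operatorname{tr}V'(g)^n$, which equals $\|V'(g)\|_n^n$. By Lemma 8.1 the local trace is $O(p^{1/2})$ for $p\nmid s(\mathbf h)$, and it is always $O(p)$. Lemma 6.2 then gives (8.4).

Finally $\mathsf EV'=0$, because $\mathsf EW_{d'}=0$ and $\mathrm{SL}_2$ is normal in $\mathrm{GL}_2$. By (8.1), (8.2) and (8.4),

$$\int\|\mathsf T_{r_2}V'\|\ll|||\mathsf T_{r_2}V'|||_n\ll Y^{5-7}q^\varepsilon.$$

Together with (8.3) this proves Lemma 7.1. □

## 9. Estimation of the character sums

It remains to prove Lemmas 2.2, 6.1 and 8.1. Let $\mathbb F$ be a finite field of odd order, with quadratic character $\chi$ and a nontrivial additive character $e$. Put $a(x,y)=\sum_z\chi(z(z-x)(z-y))$.

For fixed $y\neq0$, the function $-a(x,y)$ is the trace function of the Legendre sheaf on $x\neq0,y,\infty$. This sheaf is tame, of rank two, and pure of weight one. Its geometric monodromy group is $\mathrm{SL}_2$, and its local monodromies at $0$ and $y$ are nontrivial unipotents. In particular $|\kappa(x,y)|\leqslant2|\mathbb F|^{-1/2}$.

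*Proof of Lemma 2.2.* (i) The number $|\mathbb F|\mathfrak g(\psi)$ is the trace of Frobenius on $H^1_c$ of a tame, geometrically irreducible sheaf of rank two and weight one on $\mathbb P^1\setminus\{0,1,\infty\}$. This space has dimension two, so $|\mathfrak g(\psi)|\leqslant2$ by [De]. Direct summation gives $\mathfrak g(\psi_0)=(1+\chi(-1))/|\mathbb F|$. The row and column of $\kappa$ at $0$ add at most $1$ to the norm.

(ii) In $|\mathbb F|^{-1}\sum\kappa(x,y)e(mx-m'y)$, open $\kappa$ and put $x=z-uv$, $y=z-v$. The sums over $z$ and $v$ are Gauss sums. What remains is

$$\chi(-1)|\mathbb F|^{-1}\chi(m-m')\sum_u\chi\big(u(u-1)(mu-m')\big)=\chi(-1)\kappa(m,m').$$

(iii) The function $\kappa(1,t)$ is the trace function of a geometrically irreducible perverse sheaf on $\mathbb G_m$, pure of weight zero and of Euler characteristic two. Its only singularity is $t=1$, so it is not isomorphic to a nontrivial multiplicative translate of itself. We have $\kappa(1,1/t)=\chi(-1)\kappa(1,t)$. So it is arithmetically self-dual for convolution, after a twist by $i^{\deg}$ if $p\equiv3\pmod4$.

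N. Katz [K2, Chapter 14] shows that such an object has arithmetic and geometric Tannakian group $\mathrm{SL}_2$. By [K2, Chapter 28], the Mellin transforms of such objects of bounded rank become equidistributed for the Sato–Tate measure as $p\to\infty$. That measure has second moment $1$ and fourth moment $2$. □

For the two trace estimates we read off weights from a mean square over all extension fields. This device appears in [CI, §13], and it was developed systematically by J. Xu [Xu] and in [FKMS]. In general it gives only generic bounds. Here it gives a bound at *every* configuration of distinct points, because the sheaves involved are lisse.

For points of $\mathbb P^1$ write $[u,v]=u_1v_2-u_2v_1$. Take a directed multigraph with all degrees even, having $s\geqslant1$ marked vertices and $N$ others. Place the marked vertices at distinct points $\mathbf P=(P_1,\dots,P_s)$, and put

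$$S(\mathbf P;\mathbb F)=\sum\ \prod_{\text{edges }uv}\chi([u,v]).$$

The sum is over all placements of the other vertices in $\mathbb P^1(\mathbb F)$. It does not depend on the choice of homogeneous coordinates.

LEMMA 9.1. *Let $\mathbf P$ be defined over $\mathbb F_p$. Let $\mathcal Y$ be the variety of configurations of distinct points obtained by letting $j$ of the $P_i$ move. Suppose that*

$$\sum_{\mathbf P'\in\mathcal Y(\mathbb F)}|S(\mathbf P';\mathbb F)|^2\ll|\mathbb F|^{j+w}$$

*for all finite $\mathbb F/\mathbb F_p$, with any constant independent of $\mathbb F$. Then $|S(\mathbf P;\mathbb F_p)|\leqslant(N+s)^{2N}p^{w/2}$.*

*Proof.* Let $\mathcal X_i$ be the scheme over $\mathbb Z[\frac12]$ of $i$ distinct ordered points of $\mathbb P^1$. Sort the placements according to which vertices coincide. There are at most $(N+s)^N$ patterns. Each gives either zero, or the sum along a fibre of $\mathcal X_{s+N'}\to\mathcal X_s$, with $N'\leqslant N$, of the trace function of a lisse $2$-adic sheaf of rank one and order at most two.

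The map $\mathcal X_{i+1}\to\mathcal X_i$ is a projective line with $i$ disjoint sections removed. Its base is regular, with generic point of characteristic zero. Hence every lisse sheaf is tame along the sections, and its direct images with compact support are lisse [K1, §4.7]. By the Euler characteristic formula, their total rank is at most $i$ times the original rank.

Iterating, we see that $S(\,\cdot\,;\mathbb F)$ is the trace function of a virtual lisse sheaf on $\mathcal X_s$ of total rank at most $(N+s)^{2N}$. By [De] this sheaf is mixed in characteristic $p$.

Restrict it to $\mathcal Y$, which is smooth and geometrically connected. Write the restriction as $\sum n_i\mathcal G_i$, with $n_i\neq0$ and the $\mathcal G_i$ distinct, arithmetically irreducible and pure. Let $w'$ be the largest weight which occurs.

By the trace formula, Deligne's theorem and Schur's lemma, the sequence $p^{-m(j+w')}\sum_{\mathcal Y(\mathbb F_{p^m})}|S|^2$ has Cesàro mean $\sum n_i^2\geqslant1$, the sum being over the $\mathcal G_i$ of weight $w'$. The hypothesis therefore forces $w'\leqslant w$, and the bound follows. □

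Our matrices have the required shape. Consider the projectively invariant expression

$$|\mathbb F|^{-1}\sum_{z\in\mathbb P^1(\mathbb F)}\chi\big([x,y][z,x][z,y][z,P][z,Q][P,Q]\big).\tag{9.1}$$

It equals $\kappa^P(x,y)$ when $Q=\infty$ and $x,y\neq\infty$. It equals $U^h(x,y)$ when $(P,Q)=(P_h,Q_h)$ and $x,y\neq P,Q$. A condition $u\neq v$ is imposed by a double edge, and marked points which coincide are merged.

*Proof of Lemma 6.1.* By (9.1) the trace is $|\mathbb F|^{-n}S$, with $N=2n$ and $s\leqslant n+1$. Let the six points move. By Lemma 9.1 it suffices to show that, for any matrix $X$,

$$|\mathbb F|^{-6}\sum_{P_1,\dots,P_6\in\mathbb F}|\operatorname{tr}(X\kappa^{P_1}\cdots\kappa^{P_6})|^2\ll\|X\|^2.\tag{9.2}$$

Conjugate by the Fourier transform. Then $\kappa^P$ becomes $\pm e(P(x-y))\kappa(x,y)$, and $X$ becomes $\hat X$, say. Put $K_t(x,y)=\kappa(x,y)\kappa(x+t,y+t)$. By orthogonality the left side of (9.2) is

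$$\sum_{t\in\mathbb F}\sum_{x,y}\hat X(y,x)\overline{\hat X(y+t,x+t)}\,K_t^6(x,y)\leqslant|\mathbb F|\,\|X\|^2\sum_t\max_{x,y}|K_t^6(x,y)|,$$

where $K_t^6$ is the matrix power. The entries of $K_t$ are $O(|\mathbb F|^{-1})$. So are those of $K_0^6$, which settles the term $t=0$.

For $t\neq0$ we show that $\|K_t\|\ll|\mathbb F|^{-1/4}$. The rows and columns of $K_t$ have norm $O(|\mathbb F|^{-1/2})$. It will follow that the entries of $K_t^6$ are $O(|\mathbb F|^{-2})$, which proves (9.2).

By homogeneity take $t=1$. For $y\neq0,-1$, the function $x\mapsto a(x,y)a(x+1,y+1)$ comes from a tensor product $\mathcal H_y$ of two Legendre sheaves. The first factor has nontrivial unipotent monodromy at $0$, where the second is lisse. By Goursat's lemma the joint monodromy group is $\mathrm{SL}_2\times\mathrm{SL}_2$, so $\mathcal H_y$ is geometrically irreducible.

Moreover $\mathcal H_y$ is ramified at $y$, while $\mathcal H_{y'}$ is not if $y'\neq y$. By [De] the columns $y$ and $y'$ of $K_1$ have inner product $O(|\mathbb F|^{-3/2})$. The Gram matrix of these columns thus has norm $O(|\mathbb F|^{-1/2})$. The two omitted columns add $O(|\mathbb F|^{-1/2})$ to $\|K_1\|$, and the claim follows. □

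*Proof of Lemma 8.1.* By the description of $A_p$ and $E_p$ in §7, $W_p$ differs from the off-diagonal part of $A_p$ by a matrix of trace norm $O(1)$. That part is a fixed linear combination of the off-diagonal parts of $U^*U$ and $(U^*U)^2$. It therefore suffices to treat a product of conjugates of these two matrices. By (9.1) its trace is a sum $S$ times a power of $|\mathbb F|$.

Let the isolated point $P$ move, and choose coordinates so that its partner $Q$ is $\infty$. The factor belonging to $P$ has the form

$$\Theta^P(x,y)=\Theta\Big(\frac{x-P}{y-P}\Big),$$

where $\Theta$ is real and supported on $\mathbb F\setminus\{0,1\}$. Since $\|U\|\leqslant2$, both $\sum\Theta(t)$ and $\sum\Theta(t)^2$ are bounded. In particular $\|\Theta^P\|_2^2\ll|\mathbb F|$.

Let $P\neq P'$. The map $(x,y)\mapsto\big(\frac{x-P}{y-P},\frac{x-P'}{y-P'}\big)$ is a bijection from the pairs $x\neq y$ in $\mathbb F\setminus\{P,P'\}$ onto the pairs $t\neq t'$ in $\mathbb F\setminus\{0,1\}$. So the inner product of $\Theta^P$ and $\Theta^{P'}$ is $(\sum\Theta)^2-\sum\Theta^2\ll1$.

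The Gram matrix of the $\Theta^P$ thus has norm $O(|\mathbb F|)$. If $X$ is the product of the other factors, we get

$$\sum_P|\operatorname{tr}(X\Theta^P)|^2\ll|\mathbb F|\,\|X\|_2^2\ll_n|\mathbb F|^2.$$

Lemma 9.1 with $j=1$ completes the proof. □
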